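# Quaternionic rigidity and flexibility of complex hyperbolic lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kim, Klingler and Pansu proved that cocompact lattices of $SU(n,1)$, $n\ge2$, are locally rigid in $Sp(n,1)$, $U(2n,2)$ and $SO(4n,4)$, up to twisting in the centralizer. We extend this to all lattices and to whole connected components of the representation space. For $n\ge 3$ we also extend it from $Sp(n,1)$ to $SL(n+1,\mathbb H)$. This last restriction is sharp: four cocompact Deligne–Mostow lattices have finite index subgroups with Zariski dense deformations in $SL(3,\mathbb H)$ and in $SL(6,\mathbb R)$.

## 1. Introduction

Let $n\ge2$. Let $V=\mathbb C^{n+1}$ carry a Hermitian form $\langle\,,\rangle$ of signature $(n,1)$, linear in the first variable. Put $L=SU(V)$ and let $\Gamma\subset L$ be a lattice. Given an embedding $\iota:L\to G$, let $Z$ be the centralizer of $\iota(L)$. A homomorphism $\Gamma\to G$ is *standard* if it is conjugate to
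$$\iota\chi:\gamma\mapsto\iota(\gamma)\chi(\gamma)\qquad\text{for some }\chi\in\operatorname{Hom}(\Gamma,Z).$$
The general problem posed in [KKP] is whether $\iota|_\Gamma$ has other deformations.

### Previous results

For cocompact $\Gamma$, all representations near $\iota|_\Gamma$ are standard when $G=SU(n+1,1)$ (Goldman–Millson [GM1]) and when $G=Sp(n,1)$, $U(2n,2)$ or $SO(4n,4)$ [KKP]. Klingler [Kl] gave general sufficient conditions for local rigidity of cocompact lattices. Kim and Zhang [KZ2] gave an elementary criterion and further examples.

Global rigidity is known for all lattices in $SU(s,1)$ [C, BI, KM1]. For cocompact lattices it is also known in $Sp(s,1)$ (García-Prada–Toledo [GT]) and for maximal representations in Hermitian groups (Koziarz–Maubon [KM2]). Pozzetti [P] proved local rigidity of diagonal embeddings in unitary groups.

All of these are rigidity theorems. To my knowledge, no Zariski dense deformation of $\iota|_\Gamma$ in a larger simple group was known for any $n\geq2$.

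### New results

We consider two families of groups $\hat G\supset\iota(L)$.

**(O)** $\hat G=O(E)\cong O(2pn+r,2p)$, where $p\ge1$, $r\ge0$ and $E=(V\otimes\mathbb C^p)_{\mathbb R}\oplus\mathbb R^r$. The spaces $\mathbb C^p$ and $\mathbb R^r$ are positive definite, and $L$ acts through $V$.

**(SL)** For $\varepsilon=\pm1$,
$$\hat G=G_\varepsilon=\left\{\begin{pmatrix}a&b\\ \varepsilon\bar b&\bar a\end{pmatrix}\in SL(V\oplus\bar V)\right\},\qquad \iota(g)=\begin{pmatrix}g&0\\0&\bar g\end{pmatrix}.$$
Thus $G_{-1}=SL(n+1,\mathbb H)$ and $G_{1}=SL(2n+2,\mathbb R)$, with the natural embeddings of $L$.

The centralizer $\hat Z$ of $\iota(L)$ in $\hat G$ is $U(p)\times O(r)$ in case (O) and $U(1)$ in case (SL).

**Theorem A.** *Let $\Gamma\subset SU(n,1)$ be any lattice, cocompact or not. Assume $n\ge2$ in case (O) and $n\ge3$ in case (SL). Let $G$ be a closed subgroup of $\hat G$ containing $\iota(L)$. Then the standard representations form an open and closed subset of $\operatorname{Hom}(\Gamma,G)$. In particular, the whole connected component of $\iota|_\Gamma$ consists of standard representations.*

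Case (O) with $p=2$, $r=0$ contains the three groups of [KKP]. For cocompact $\Gamma$, the local statement at $\iota|_\Gamma$ is within reach of the criteria of [Kl, KZ2]. What Theorem A adds is non-uniform lattices and the global conclusion.

The main result is that case (SL) fails for $n=2$. Consider the weights
$$\mu=\tfrac15(2,2,2,2,2),\quad \tfrac18(3,3,4,3,3),\quad \tfrac1{12}(5,5,6,4,4),\quad\tfrac1{12}(5,5,8,3,3).\tag{1}$$
Each defines a cocompact Deligne–Mostow lattice in $PU(2,1)$, and the third is non-arithmetic [DM]. In §4 we define a lift $\Gamma_\mu\subset U(2,1)$ of this lattice.

**Theorem B.** *Let $\mu$ be as in (1), and let $\Gamma$ be a torsion-free subgroup of finite index in $\Gamma_\mu\cap SU(2,1)$. Let $G=SL(3,\mathbb H)$ or $SL(6,\mathbb R)$. There is a real analytic path $\rho_t\in\operatorname{Hom}(\Gamma,G)$ with $\rho_0=\iota|_\Gamma$ such that, for all small $t\neq0$, the representation $\rho_t$ is discrete, faithful and Zariski dense in $G$.*

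Hence the rigidity theorem for $Sp(n,1)$ extends to $SL(n+1,\mathbb H)$, for all lattices, if and only if $n\ge3$.

The exception comes from the isomorphism $\Lambda^2V\cong\bar V$ for $n=2$. Because of it, $H^1(\Gamma,\Lambda^2V)$ can be nonzero. In case (O), its contribution to the second order obstruction has the same sign as that of $H^1(\Gamma,S^2V)$. In case (SL) the signs are opposite. For the lattices (1) we show that the full obstruction can be made to cancel.

Section 2 combines the positivity argument of [GM1, KKP] with a cusp computation in the style of Zucker [Z]. Section 4 uses a version with parameters of Katz's middle convolution [Ka], which is related to the Long–Moody construction [HN].

## 2. A positive Hermitian form on cohomology

Let $\zeta\in H_2(\Gamma,\mathbb R)$. If a $\Gamma$-module has an invariant Hermitian form, its first cohomology has the Hermitian form
$$h(a,b)=-i\,\zeta(\langle a\cup b\rangle).$$
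Tensor products carry the product Hermitian forms. Write $\mathfrak l=\operatorname{Lie}L$.

**Proposition 1.** *For every lattice $\Gamma\subset L$ there is a class $\zeta$ such that, for every finite-dimensional unitary $\Gamma$-module $U$:*

1. *$H^1(\Gamma,\mathfrak l_{\mathbb C}\otimes U)=0$, and $H^1(\Gamma,\Lambda^2V\otimes U)=0$ if $n\ge3$;*
2. *$h$ is positive definite on $H^1(\Gamma,V\otimes U)$ and on $H^1(\Gamma,V\otimes V\otimes U)$.*

*Proof.* Restriction to a finite index subgroup is injective, and $\zeta$ can be pushed forward. So we may assume that $\Gamma$ is neat. Let $\mathbb B$ be the ball of negative lines $\ell\subset V$, and let $M=\Gamma\backslash\mathbb B$, with Kähler form $\omega$. For an irreducible complex $L$-module $W$, give the flat bundle $W\otimes U$ the positive definite metric defined by an admissible inner product on $W$ [MM].

*Step 1: every class in $H^1(M,W\otimes U)$ has an $L^2$ harmonic representative.*

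A cusp of $M$ has the form $(\Gamma_N\backslash N)\times[0,\infty)$, where $N$ is a Heisenberg group. The nilpotent group $\Gamma_N$ has no cohomology in a finite-dimensional unitary module without invariants, and it acts unipotently on $W$. With van Est's theorem this gives
$$H^1(\Gamma_N,W\otimes U)=H^1(\mathfrak n,W)\otimes U^{\Gamma_N}.$$

Parametrize the cusp by $u\exp(tY)\cdot o$, with $u\in N$ and $Y=\operatorname{diag}(1,0,\dots,0,-1)$ in a suitable basis. The volume element is $e^{-2nt}\,du\,dt$. A Lie algebra cocycle of $Y$-weight $s$ defines a closed form of pointwise norm proportional to $e^{-st}$. This form is $L^2$ if $s+n>0$.

Write the highest weight of $W$ plus the half-sum of positive roots as $(l_0>\dots>l_n)$. By Kostant's theorem [Ko], the weights on $H^1(\mathfrak n,W)$ satisfy
$$s+n\in\{l_1-l_n,\ l_0-l_{n-1}\}.$$
Both numbers are positive since $n\ge2$. Correcting by an exact form in each cusp, we can therefore represent any class by a closed $L^2$ form. This form differs from its harmonic projection by an $L^2$ limit of exact forms. The difference pairs to zero with all compactly supported closed forms, so it is exact by Poincaré duality.

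*Step 2: the shape of harmonic forms.*

For compactly supported $1$-forms, the Matsushima–Murakami formula [MM] gives
$$\|d\eta\|^2+\|d^*\eta\|^2\ge\int_M(T\eta,\eta),$$
where $T\ge0$ is a pointwise algebraic operator determined by $W$. The formula is local, so the flat unitary factor $U$ does not affect it. Apply it to $f\eta$, where $\eta$ is $L^2$ harmonic and $f$ runs through exhausting cutoff functions with $\sup|df|\to0$. We get $T\eta=0$ everywhere.

The kernel of $T$ is known [R]; see also [KKP, §§3–4] and [KZ1]:

- It is zero unless $W$ is a symmetric power of $V$ or of $\bar V$.
- For $W=S^kV$ with $k\geq1$, its elements at $\ell\in\mathbb B$ are $(0,1)$-forms with values in $S^k(\ell^\perp)$.

This proves (1). It also shows that for $W=V$ or $S^2V$ and $\eta\ne0$,
$$-i\int_M\langle\eta\wedge\eta\rangle\wedge\omega^{n-1}>0,\tag{2}$$
because $\langle\,,\rangle$ is positive on $\ell^\perp$.

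Now let $n=2$ and $W=\Lambda^2V\cong\bar V$. By conjugation, $\eta$ has type $(1,0)$. Its values lie in $(\ell\wedge\ell^\perp)\otimes U$, where the Hermitian form is negative definite. The two sign changes cancel, so (2) holds again.

*Step 3: the class $\zeta$.*

In each cusp, $\omega$ has a bounded primitive $\theta$, a multiple of $d^ct$. Cutting off $\theta\wedge\omega^{n-2}$ gives a bounded form $\beta$ such that $\omega^{n-1}-d\beta$ has compact support. Let $\zeta$ be the Poincaré dual of this closed form.

For $\eta$ as above, $\langle\eta\wedge\eta\rangle\wedge\beta$ and its differential are integrable. By Gaffney's Stokes theorem on complete manifolds, the differential has integral zero. Thus the left side of (2) equals $h([\eta],[\eta])$. Since $V\otimes V=S^2V\oplus\Lambda^2V$ orthogonally, the second assertion follows. ∎

## 3. Proof of Theorem A

### 3.1. The obstruction

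**Lemma 2.** *Let $H$ be a closed subgroup of a Lie group $G$, with an $H$-invariant splitting $\mathfrak g=\mathfrak h\oplus\mathfrak m$. Let $\varphi\in\mathfrak g^*$ be $H$-invariant and zero on $\mathfrak m$. Let $\Gamma$ be finitely generated, $\zeta\in H_2(\Gamma,\mathbb R)$ and $\rho\in\operatorname{Hom}(\Gamma,H)$. Suppose that*
$$q(c):=\zeta(\varphi[c\cup c])\ne0\quad\text{for all nonzero }c\in H^1(\Gamma,\mathfrak m).$$
*Then every homomorphism $\Gamma\to G$ near $\rho$ is conjugate into $H$ by an element near $1$.*

*Proof.* Fix a finite symmetric generating set $S$, and let $\rho_k\to\rho$. For each $\gamma$ and large $k$, write uniquely
$$\rho_k(\gamma)=e^{y_k(\gamma)}u_k(\gamma),\qquad u_k(\gamma)=e^{x_k(\gamma)}\rho(\gamma),$$
with $y_k(\gamma)\in\mathfrak m$ and $x_k(\gamma)\in\mathfrak h$ small. To first order, conjugation by $\exp\mathfrak m$ changes $y_k$ by an arbitrary coboundary. By the implicit function theorem, after conjugating by elements tending to $1$, we may assume that $y_k|_S$ lies in a fixed complement of $B^1(\Gamma,\mathfrak m)$ in $\mathfrak m^S$.

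Put $\epsilon_k=\max_S|y_k|$. We must show that $\epsilon_k=0$ for large $k$. Suppose that $\epsilon_k>0$ along a subsequence. With $a=y_k(\gamma)$ and $b=\operatorname{Ad}(u_k(\gamma))y_k(\delta)$, the Campbell–Hausdorff formula gives
$$y_k(\gamma\delta)=a+b+O_2,\qquad u_k(\gamma\delta)=\exp\big(\tfrac12[a,b]_{\mathfrak h}+O_3\big)\,u_k(\gamma)u_k(\delta),$$
where $O_d$ denotes terms of order at least $d$ in $(a,b)$. By the first identity and induction on word length, a subsequence of $y_k/\epsilon_k$ converges pointwise to a cocycle $c$. By our normalization, $c$ is not a coboundary.

Near $1\in H$, the function $\varphi\circ\log$ is additive and conjugation invariant. So the second identity gives
$$\varphi x_k(\gamma\delta)-\varphi x_k(\gamma)-\varphi x_k(\delta)=\tfrac12\epsilon_k^2\,\varphi[c(\gamma),\gamma c(\delta)]+o(\epsilon_k^2).$$
Evaluate this on a finite $2$-cycle representing $\zeta$. The left side gives zero, so $q(c)=0$. This is a contradiction. ∎

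### 3.2. Computing $q$

Take $\zeta$ from Proposition 1. Let $\hat{\mathfrak m}\subset\hat{\mathfrak g}$ be the sum of the nontrivial irreducible $L$-submodules. Let $\Gamma$ act through $\iota\chi$, for any $\chi:\Gamma\to\hat Z$. We use $\varphi=-B(J,\cdot)$, where $B$ is an invariant symmetric form on $\hat{\mathfrak g}$ and $J\in\hat{\mathfrak g}$ is fixed by $\iota(L)\hat Z$. Then $\varphi$ vanishes on $\hat{\mathfrak m}$, and $\varphi[x,y]=-B([J,x],y)$.

*Case (O).* Let $J$ be $i$ on $V\otimes\mathbb C^p$ and $0$ on $\mathbb R^r$. Let $B$ be the natural form on $\hat{\mathfrak g}=\Lambda^2_{\mathbb R}E$. Then
$$\hat{\mathfrak m}=(\mathfrak l\otimes\operatorname{Herm}_p)\ \oplus\ \Lambda^2_{\mathbb C}(V\otimes\mathbb C^p)\ \oplus\ (V\otimes\mathbb C^p\otimes_{\mathbb R}\mathbb R^r).$$
The first summand has no $H^1$. On the other two, $\operatorname{ad}J$ is $2i$ and $i$ respectively, and $B$ is a positive multiple of $\operatorname{Re}\langle\,,\rangle$. They are orthogonal, and on the cohomology of each, $q(c)$ is a positive multiple of $h(c,c)$. The second is an orthogonal direct summand of $V\otimes V\otimes(\mathbb C^p)^{\otimes 2}$. By Proposition 1, $q$ is positive definite on $H^1(\Gamma,\hat{\mathfrak m})$.

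*Case (SL).* Let $J=\operatorname{diag}(i,-i)$ and let $B$ be the trace form. Identify $V\otimes V$ with $\operatorname{Hom}(\bar V,V)$ by letting $v_1\otimes v_2$ send $\bar v$ to $\langle v_2,v\rangle v_1$. Then $\hat{\mathfrak m}=\mathfrak l_{\mathbb C}\oplus(V\otimes V)$.

Let $\tau$ be the flip of $V\otimes V$. For $x=v_1\otimes v_2$ and $x'=v_1'\otimes v_2'$ we have
$$\operatorname{tr}(x\bar x')=\langle v_1,v_2'\rangle\langle v_2,v_1'\rangle=\langle x,\tau x'\rangle.$$
Extend $\varphi$ complex linearly to $\mathfrak{sl}(V\oplus\bar V)$. For classes $x,x'\in H^1(\Gamma,V\otimes V)$ we obtain
$$c(x,x'):=\begin{pmatrix}0&x\\ \bar x'&0\end{pmatrix},\qquad q(c(x,x'))=-4i\,\zeta(\operatorname{tr}(x\cup\bar x'))=4h(x,\tau x').\tag{3}$$
The classes with values in $\hat{\mathfrak g}$ are those with $x'=\varepsilon x$. If $n\ge3$, Proposition 1 gives $\tau x=x$, and $q=4\varepsilon h$ is definite on $H^1(\Gamma,\hat{\mathfrak m})$.

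### 3.3. End of the proof

*Openness.* The group $Z=G\cap\hat Z$ is compact. Let $H=\iota(L)Z$, and let $\mathfrak m$ be an $H$-invariant complement of $\mathfrak h$ in $\mathfrak g$. It has no $L$-invariants, so it is a direct summand of the $H$-module $\hat{\mathfrak m}$. By §3.2, Lemma 2 applies at every $\iota\chi$. Thus a representation near $\iota\chi$ is conjugate to a nearby representation into $H$.

Since $\Gamma$ is finitely presented, the latter lifts through the finite covering $L\times Z\to H$ to a representation near $(\mathrm{incl},\chi)$. Since $H^1(\Gamma,\mathfrak l)=0$, Weil's criterion shows that its first component is conjugate to the inclusion. So the representation is standard.

*Closedness.* Suppose that $g_k(\iota\chi_k)g_k^{-1}$ converges. As $Z$ is compact, we may assume $\chi_k\to\chi$. It suffices to show that $(g_k)$ is bounded.

If it is not, a subsequence of $g_k^{-1}o$ tends to a point at infinity in the symmetric space of $\hat G$. For each $\gamma$, the displacement of $g_k^{-1}o$ under $\iota\chi_k(\gamma)$ is bounded. So $\iota\chi(\Gamma)$ fixes the limit point and lies in a proper parabolic subgroup. By Borel density and compactness of $\hat Z$, the Zariski closure of $\iota\chi(\Gamma)$ contains $\iota(L)$. Hence the semisimple group $\iota(L)$ lies in a Levi factor of that parabolic, and centralizes a nontrivial split torus. This contradicts compactness of $\hat Z$. ∎

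## 4. Representations of Deligne–Mostow lattices

From now on $n=2$, and $\mu=(\mu_1,\dots,\mu_5)$ is one of the weights (1). Put $m=\mu_4=\mu_5$. The following properties are checked by inspection.

- **(W1)** $\sum\mu_i=2$, and $\mu_i+\mu_j\neq1$ for $i\ne j$. If $\mu_i+\mu_j<1$, then $k_{ij}=(1-\mu_i-\mu_j)^{-1}$ is an integer.
- **(W2)** If $i<j\le3$ and $\mu_i+\mu_j<1$, then $2mk_{ij}\in\mathbb Z$.
- **(W3)** $2(\mu_l+m)\notin\mathbb Z$ for $l\le3$.

Write $e(s)=e^{2\pi is}$. For $l=1,2,3$ set
$$\lambda=e(m),\qquad a_l=e(\mu_l),\qquad b_l=\lambda^{-2}a_l^{-1},\qquad\lambda_l=\lambda a_l=(\lambda b_l)^{-1}.$$
If $\{i,j,l\}=\{1,2,3\}$, then $b_l=e(\mu_i+\mu_j)$. The numbers $1,a_l,b_l$ are distinct, and
$$\lambda^2\neq1,\qquad\lambda_l^2\ne1,\qquad a_1a_2a_3=\lambda^{-2},\qquad b_1b_2b_3=\lambda^{-4}.$$

Let $\mathcal F$ be a local system on $\mathbb P^1$ minus $s$ points, with local monodromies $g_1,\dots,g_s$. Write $\mathcal F_*$ for its direct image on $\mathbb P^1$. Then $H^0(\mathbb P^1,\mathcal F_*)$ and $H^2(\mathbb P^1,\mathcal F_*)$ are the invariants and coinvariants of the monodromy. The group $H^1(\mathbb P^1,\mathcal F_*)$ is the *parabolic cohomology*: the classes in $H^1$ of the fundamental group that vanish on each $\langle g_i\rangle$. The Euler characteristic is
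$$\chi(\mathbb P^1,\mathcal F_*)=(2-s)\operatorname{rk}\mathcal F+\sum_i\dim\ker(g_i-1).\tag{4}$$

### 4.1. An exact functor

Let $\mathcal C$ be the category of finite-dimensional complex vector spaces with three diagonalizable operators $A_1,A_2,A_3$ such that
$$\operatorname{Spec}A_l\subset\{1,a_l,b_l\},\qquad A_1A_2A_3=\lambda^{-2}.$$
Put $(x_1,x_2,x_3)=(0,1,\infty)$. We regard an object $\mathcal L$ as a local system on $\mathbb P^1\setminus\{x_1,x_2,x_3\}$ with monodromies $A_1,A_2,\lambda^2A_3$.

We need two particular objects. The first, $\mathcal L_1$, has rank one and $A_l=a_l$. The second, $\mathcal L_2$, has rank two, and $A_l$ has eigenvalues $1,b_l$. To construct it, take
$$A_1=\begin{pmatrix}b_1&1\\0&1\end{pmatrix},\qquad A_2=\begin{pmatrix}1&0\\ s&b_2\end{pmatrix},$$
with $s$ chosen so that $\operatorname{tr}A_1A_2=\lambda^{-2}(1+b_3^{-1})$. This object is irreducible. Indeed, an invariant line would give $\lambda^2\prod_{l\in I}b_l=1$ for some $I\subset\{1,2,3\}$, whereas each such product is $\lambda^{\pm2}$ or some $a_l^{\pm1}$.

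Let
$$Q=\{(x_4,x_5)\in(\mathbb C\setminus\{0,1\})^2:x_4\ne x_5\}=M_{0,5},\qquad\Pi=\pi_1(Q).$$
On the universal five-punctured sphere over $Q$, with fibre coordinate $z$, let $\mathcal K$ be the rank one local system spanned by the branches of $\kappa^m$, where
$$\kappa=\frac{(z-x_4)(z-x_5)}{x_4-x_5}.$$
In the coordinate $w=1/z$, with $w_i=1/x_i$, this function has the same form apart from a factor independent of the point of $Q$:
$$\kappa=-w^{-2}\,\frac{(w-w_4)(w-w_5)}{w_4-w_5}.\tag{5}$$

On each fibre, $\mathcal L\otimes\mathcal K$ has local monodromies $A_1,A_2,A_3,\lambda,\lambda$. The spaces
$$\mathcal T(\mathcal L)=H^1(\mathbb P^1,(\mathcal L\otimes\mathcal K)_*)$$
form a local system on $Q$, that is, a $\Pi$-module. The corresponding $H^0$ and $H^2$ vanish because $\lambda\ne1$. Taking local invariants is exact because the local monodromies are semisimple. So **$\mathcal T$ is an exact $\mathbb C$-linear functor**. By (4), both $\mathcal T(\mathcal L_1)$ and $\mathcal T(\mathcal L_2)$ have dimension $3$.

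Let $T_{ij}\in\Pi$ be a positive meridian of the boundary divisor $x_i=x_j$ of $\overline M_{0,5}$. It is defined up to conjugacy.

**Lemma 3.** *Each $T_{ij}$ acts diagonalizably on $\mathcal T(\mathcal L)$, as follows.*

1. *$T_{45}$ has eigenvalue $\lambda$ with multiplicity $\operatorname{rk}\mathcal L$. Its other eigenvalues are $\lambda^{-1}$.*
2. *For $l\le 3$, $T_{l4}$ and $T_{l5}$ have eigenvalues $\lambda_l$ and $\lambda_l^{-1}$, with the multiplicities of $a_l$ and $b_l$ in $A_l$ respectively. Their other eigenvalues are $1$.*
3. *If $\{i,j,l\}=\{1,2,3\}$, the eigenvalues of $T_{ij}$ lie in $\{\lambda^{\pm1},\lambda_l^{\pm1}\}$.*

*Proof.* Let $I$ be $\{4,5\}$ in the first case, $\{l,4\}$ or $\{l,5\}$ in the second, and $\{l,4,5\}$ in the third. Place the points indexed by $I$ in a small disc $D$ containing no other marked point. Centre $D$ at $x_5$ in the first case and at $x_l$ otherwise. Use the centred coordinate $w$, which is $z-x_5$, $z-x_l$ or $1/z$. The meridian is the loop $w_i(t)=e(t)w_i$, for $i\in I$ and $0\le t\le1$.

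Put $\mathcal F=\mathcal L\otimes\mathcal K$. In the three cases, its monodromy along $\partial D$ is $\lambda^2$, $\lambda A_l$ and $\lambda^2A_l$. None of these has eigenvalue $1$. So $\partial D$ has no cohomology, and Mayer–Vietoris gives a decomposition preserved along the loop:
$$\mathcal T(\mathcal L)=H^1(D,\mathcal F_*)\oplus H^1(\mathbb P^1\setminus D,\mathcal F_*).\tag{6}$$

Outside $D$, the factors $(1-w_i(t)/w)^m$, $i\in I$, are single-valued. Only the factor $(w_4-w_5)^{-m}$ can contribute monodromy; when $l=3$ we use (5) here. So the meridian acts on the second summand by a scalar $\sigma$. We have $\sigma=\lambda^{-1}$ if $4,5\in I$, and $\sigma=1$ otherwise.

Inside $D$, the system $\mathcal F$ is a sum of rank one systems. Apart from the factor $(w_4-w_5)^{-m}$ and single-valued units, each is spanned by a function
$$w^\nu\prod_{i\in I\cap\{4,5\}}(w-w_i)^m.$$
Here $\nu=0$ in the first case, and otherwise $e(\nu)$ is an eigenvalue of $A_l$. This function is homogeneous in $w$ and the $w_i$. The substitution $w=e(t)w'$ therefore shows that the meridian acts on the cohomology of this summand by $\sigma$ times its monodromy along $\partial D$.

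By an Euler characteristic count, the dimension of that cohomology is one less than the number of points of $D$ with nontrivial monodromy. In the first case each summand thus contributes the eigenvalue $\lambda$ once. In the second it contributes $\lambda e(\nu)$ once if $e(\nu)\ne1$, and nothing otherwise. In the third it contributes only the eigenvalue $\lambda e(\nu)$. ∎

### 4.2. Descent to the lattice

Put $V=\mathcal T(\mathcal L_1)$. This is a Deligne–Mostow local system of weights $\mu$. Under (W1), the main results of [DM, §§10–11] give the following.

> The group $\Pi$ preserves a Hermitian form of signature $(2,1)$ on $V$, and its image in $PU(V)$ is a cocompact lattice. The covering of $Q$ defined by the kernel, completed over the space of $\mu$-stable configurations, is the ball. It is ramified to order $k_{ij}$ along the divisors $x_i=x_j$ with $\mu_i+\mu_j<1$.

Since the ball is simply connected, the kernel of $\Pi\to PU(V)$ is normally generated by these elements $T_{ij}^{k_{ij}}$.

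Define $\Gamma_\mu$ to be the image of $\Pi$ in $U(V)$. The space $Q$ is the complement of five lines in $\mathbb C^2$, so $\Pi$ is normally generated by
$$T_{14},\ T_{24},\ T_{15},\ T_{25},\ T_{45}.\tag{7}$$
By Lemma 3, every $T_{ij}$ has finite order in $\Gamma_\mu$. Hence $\det\Gamma_\mu$ is finite, and $\Gamma_\mu\cap SU(V)$ is a cocompact lattice of finite index in $\Gamma_\mu$.

**Lemma 4.** *For every $\mathcal L\in\mathcal C$, the action of $\Pi$ on $\mathcal T(\mathcal L)$ factors through $\Gamma_\mu$.*

*Proof.* Let $\mu_i+\mu_j<1$ and $k=k_{ij}$. We go through the cases of Lemma 3.

1. Here $\lambda^{2k}=1$, so $T_{ij}^k$ acts as $\lambda^k$.
2. Here $\lambda_l^k=1$, so $T_{ij}^k$ acts as $1$.
3. Here $b_l^k=1$, and $\lambda^{2k}=1$ by (W2). Thus $\lambda_l^{\pm k}=\lambda^{\pm k}=\lambda^k$, and $T_{ij}^k$ acts as $\lambda^k$.

So the kernel of $\Pi\to PU(V)$ acts on all the modules $\mathcal T(\mathcal L)$ by the same scalar character. An element acting trivially on $V$ therefore acts trivially on all of them. ∎

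Let $F\lhd\Pi$ be the fundamental group of a fibre of $(x_4,x_5)\mapsto x_5$. This fibre is a four-punctured sphere. Its standard generators satisfy $g_1g_2g_3g_5=1$ and are conjugate to $T_{14},T_{24},T_{34},T_{45}$. By Lemma 3, their eigenvalues on $V$ are
$$g_l:\ (1,1,\lambda_l)\quad(l\le3),\qquad g_5:\ (\lambda^{-1},\lambda^{-1},\lambda).\tag{8}$$

**Lemma 5.** *$\mathcal T(\mathcal L_2)\cong\bar V$. The $F$-modules $V$ and $\bar V$ are irreducible and not isomorphic.*

*Proof.* First, any $F$-module with diagonalizable local monodromies (8) is irreducible. Otherwise it has a submodule and quotient of dimensions $1$ and $2$, in some order. Each $g_l$, $l\le3$, acts nontrivially on exactly one of the two pieces. The product $g_1g_2g_3$ has no eigenvalue $1$. So at least one $g_l$ acts nontrivially on the line, and at least two do on the plane. Hence exactly one acts nontrivially on the line, and $\lambda_l=\lambda^{\pm1}$. This means $a_l=1$ or $b_l=1$, which is false.

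By Lemma 3, the modules $W=\mathcal T(\mathcal L_2)$ and $\bar V$ both have the complex conjugates of (8) as local eigenvalues. So both are irreducible under $F$. We now use Katz's rigidity argument. By (4), the Euler characteristic of $\operatorname{Hom}(\bar V,W)$ is $-2\cdot9+4\cdot5=2$. Thus there is a nonzero $F$-map in one direction or the other, and it is an isomorphism.

Since $F$ is normal, Schur's lemma gives $W\cong\bar V\otimes\psi$ for a character $\psi$ of $\Pi$. Each element of (7) has the same eigenvalues on $W$ and $\bar V$, one double and one simple. Comparing the double eigenvalues gives $\psi=1$.

Finally, the eigenvalues of $g_5$ distinguish $V$ from $\bar V$. ∎

### 4.3. Extensions and their cup products

**Lemma 6.** *$\mathcal T$ sends non-split short exact sequences to non-split ones.*

*Proof.* Let $\Sigma\subset\mathbb C\setminus\{0,1\}$ be a compact deformation retract, and let $\delta>0$ be small. Pull back $\mathcal T(\mathcal L)$ by the map $\Sigma\to Q$, $x\mapsto(x+\delta,x)$. Apply (6) to the discs $D_x=\{|z-x|\le2\delta\}$. The first summand is $\mathcal L_x\otimes H^1(D_x,\mathcal K_*)$. Its second factor is a constant line, because $\kappa=w(w-\delta)/\delta$ in the coordinate $w=z-x$.

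So $\mathcal L|_\Sigma$ is a direct summand of the pullback, naturally in $\mathcal L$. A direct summand of a split exact sequence is split. ∎

Let $X=H^1(\Gamma_\mu,V\otimes V)$, and use the notation $c(x,x')$ of (3).

**Proposition 7.**

1. *The summands $H^1(\Gamma_\mu,S^2V)$ and $H^1(\Gamma_\mu,\Lambda^2V)$ of $X$ both have dimension one.*
2. *For every $x\in X$ there is a nonzero $x'\in X$ such that $c=c(x,x')$ satisfies $[c\cup c]=0$ in $H^2(\Gamma_\mu,\mathfrak{sl}(V\oplus\bar V))$.*

*Proof.* (1) By Lemma 5, $V\otimes V=\operatorname{Hom}(\bar V,V)$ has no $F$-invariants or coinvariants. By inflation–restriction, the maps
$$X\to H^1(\Pi,V\otimes V)\to H^1(F,V\otimes V)$$
are injective. The image is parabolic, because the $g_i$ have finite order in $\Gamma_\mu$.

By (8) and $\lambda^2,\lambda_l^2\ne1$, the fixed spaces of $g_1,g_2,g_3,g_5$ have dimensions $3,3,3,2$ on $S^2V$ and $1,1,1,2$ on $\Lambda^2V$. By (4), the parabolic cohomology groups have dimensions $12-11=1$ and $6-5=1$. So each summand of $X$ has dimension at most one.

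For the lower bound, let $d\ge5$ be the common denominator of the weights, and consider the cocompact Fuchsian group
$$\Delta=\langle\gamma_1,\gamma_2,\gamma_3\mid\gamma_l^d=\gamma_1\gamma_2\gamma_3=1\rangle.$$
Through the operators $A_1,A_2,\lambda^2A_3$, the category $\mathcal C$ is a full subcategory of $\Delta$-modules, closed under extensions. The first cohomology of $\Delta$ is the parabolic cohomology of the three-punctured sphere. The rank two systems $\operatorname{Hom}(\mathcal L_2,\mathcal L_1)$ and $\operatorname{Hom}(\mathcal L_1,\mathcal L_2)$ have no local invariants, since $a_l\notin\{1,b_l\}$. By (4),
$$\dim\operatorname{Ext}^1_\Delta(\mathcal L_2,\mathcal L_1)=\dim\operatorname{Ext}^1_\Delta(\mathcal L_1,\mathcal L_2)=2.$$
By Lemmas 4–6, $\mathcal T$ induces injective linear maps
$$\operatorname{Ext}^1_\Delta(\mathcal L_2,\mathcal L_1)\to \operatorname{Ext}^1_{\Gamma_\mu}(\bar V,V)=X,\qquad \operatorname{Ext}^1_\Delta(\mathcal L_1,\mathcal L_2)\to\operatorname{Ext}^1_{\Gamma_\mu}(V,\bar V)=\bar X.$$
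Hence both are isomorphisms, and (1) follows.

(2) Write $x=\mathcal T(\xi)$. For $\eta\in\operatorname{Ext}^1_\Delta(\mathcal L_1,\mathcal L_2)$, the class $\left(\begin{smallmatrix}0&\xi\\ \eta&0\end{smallmatrix}\right)$ is a first order deformation of $\mathcal L_1\oplus\mathcal L_2$. The obstruction to extending it to second order is its bracket square. For fixed $\xi$ this is linear in $\eta$. By Poincaré duality and Schur's lemma, it lies in
$$H^2(\Delta,\mathfrak{sl}(\mathcal L_1\oplus\mathcal L_2))\cong H^0(\Delta,\mathfrak{sl}(\mathcal L_1\oplus\mathcal L_2))^*\cong\mathbb C.$$
So it vanishes for some $\eta\neq0$.

For this $\eta$ we obtain a $\Delta$-module $\mathcal L_R$, free over $R=\mathbb C[t]/(t^3)$, extending the first order deformation. As an iterated extension of objects of $\mathcal C$, it belongs to $\mathcal C$. By functoriality, $\mathcal T(\mathcal L_R)$ is an $R[\Gamma_\mu]$-module. It is free over $R$, because exactness preserves the condition $\ker t=\operatorname{im}t^2$.

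Again by exactness, its reduction modulo $t^2$ is the first order deformation $c(x,x')$ of $V\oplus\bar V$, where $\bar x'=\mathcal T(\eta)\neq0$. This deformation thus extends to second order. Its bracket square vanishes with coefficients in $\mathfrak{gl}$, and hence with coefficients in the direct summand $\mathfrak{sl}$. ∎

## 5. Proof of Theorem B

Restriction embeds $X$ in $H^1(\Gamma,V\otimes V)$. By Proposition 1, $h$ is positive definite on $X$. Let $G=G_\varepsilon$.

### 5.1. An unobstructed real class

By Proposition 7(1), we can choose
$$x=x_++x_-\in X,\qquad \tau x_\pm=\pm x_\pm,\qquad h(x_\pm,x_\pm)=1.$$
Then $h(x,\tau x)=0$. Let $x'\neq0$ be given by Proposition 7(2). By (3), $h(x,\tau x')=0$ as well.

The antilinear form $h(x,\tau\,\cdot)$ is nonzero on the two-dimensional space $X$, so its kernel is a line. Thus $x'$ is a nonzero multiple of $x$. The bracket square of $c(x,x')$ is antilinear in $x'$. It follows that
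$$c=c(x,\varepsilon x)\in H^1(\Gamma,\mathfrak g)\quad\text{satisfies}\quad[c\cup c]=0\ \text{ in }H^2(\Gamma,\mathfrak g).$$

### 5.2. Integration

We use the theorem of Goldman–Millson [GM2] and Simpson [S, §2], for real groups as in [KKP, §1.3].

> Let $\Gamma$ be the fundamental group of a compact Kähler manifold, $G$ a real reductive algebraic group, and $\rho:\Gamma\to G$ a reductive representation. The analytic germ of $\operatorname{Hom}(\Gamma,G)$ at $\rho$ is isomorphic, by a map tangent to the identity, to the germ at $0$ of the cone $\{c\in Z^1(\Gamma,\mathfrak g):[c\cup c]=0\text{ in }H^2(\Gamma,\mathfrak g)\}$.

The line through a cocycle representing $c$ lies in this cone. We obtain a real analytic path $\rho_t:\Gamma\to G$ with $\rho_0=\iota|_\Gamma$ and tangent class $c$.

The representation $\rho_0$ is Anosov, because it comes from a cocompact lattice in a rank one subgroup. Anosov representations form an open set, and they have discrete image and finite kernel [GW]. Since $\Gamma$ is torsion-free, $\rho_t$ is discrete and faithful for small $t$.

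### 5.3. Zariski density

Put $\mathfrak s=\mathfrak g_{\mathbb C}=\mathfrak{sl}(V\oplus\bar V)$. We claim that $\operatorname{Ad}\rho_t$ is irreducible on $\mathfrak s$ for all small $t\ne0$.

Suppose not. Then there are nonzero $t_k\to0$ and $\operatorname{Ad}\rho_{t_k}$-invariant subspaces converging to a subspace $E_0$ with $0\neq E_0\neq\mathfrak s$. The space $E_0$ is invariant under $\rho_0(\Gamma)$, hence under $L$ by Borel density. Choose an $L$-invariant complement $E_1$ and write
$$\operatorname{Ad}\rho_t=\begin{pmatrix}A_t&B_t\\C_t&D_t\end{pmatrix},\qquad B_0=C_0=0.$$
The invariant subspaces are graphs of maps $f_k:E_0\to E_1$ with $f_k\to0$. Invariance means $C_{t_k}+D_{t_k}f_k=f_k(A_{t_k}+B_{t_k}f_k)$. At each element of $\Gamma$ this gives
$$\frac{f_k-D_0f_kA_0^{-1}}{t_k}=\frac{C_{t_k}A_0^{-1}}{t_k}+O(|f_k|).$$
The left side is a coboundary, and coboundaries form a finite-dimensional space. So the limit $\dot C_0A_0^{-1}$ is a coboundary. In other words, the $L$-equivariant map
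$$\pi:\mathfrak s\to\operatorname{Hom}(E_0,\mathfrak s/E_0)$$
induced by the bracket kills the class $c$.

The off-diagonal blocks of $\mathfrak s$ are the sum of four pairwise non-isomorphic irreducible $L$-modules:
$$S^2V,\quad\Lambda^2V,\quad S^2\bar V,\quad\Lambda^2\bar V.$$
The class $c$ has a nonzero component in the cohomology of each. If $\pi$ were nonzero on one of them, it would embed that module as a direct summand of the target. An equivariant projection onto this summand would kill the images of the other three, so $\pi(c)$ would be nonzero. Hence $\pi$ vanishes on all four.

Both off-diagonal blocks therefore normalize $E_0$. They generate the simple Lie algebra $\mathfrak s$, so $E_0$ is an ideal. This contradiction proves the claim.

The group $\rho_t(\Gamma)$ is infinite, so the complexified Lie algebra of its Zariski closure is a nonzero invariant subspace of $\mathfrak s$. By the claim it is all of $\mathfrak s$. Thus $\rho_t(\Gamma)$ is Zariski dense in $G$ for all small $t\neq0$. ∎
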